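\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,tikz}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}{Claim}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newcommand{\eps}{\varepsilon}
\newcommand{\poly}{\operatorname{poly}}
\newcommand{\cL}{\mathsf L}
\newcommand{\cM}{\mathsf M}
\newcommand{\cR}{\mathsf R}
\newcommand{\PPAD}{\textup{\textsf{PPAD}}}
\newcommand{\PLS}{\textup{\textsf{PLS}}}
\newcommand{\CLS}{\textup{\textsf{CLS}}}
\newcommand{\UEOPL}{\textup{\textsf{UEOPL}}}

\title{Envy-Free Cake-Cutting for Three Non-monotone Agents}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A cake, modeled as an interval, can always be cut into one connected piece per agent so that nobody is envious, even when enlarging a piece may lower its value. For such general valuations, an $\eps$-envy-free allocation is easy to find for two agents. For four agents, Hollender and Rubinstein (2023) showed that the problem is \PPAD-complete and needs $\poly(1/\eps)$ communication, and they asked what happens for three. Hollender, Maystre, and Risse (2026) obtained a query lower bound and \UEOPL-hardness by way of the Jordan curve problem. The exact computational complexity and the communication complexity remained open.

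We prove that the three-agent problem is \PPAD-complete and needs $\poly(1/\eps)$ randomized communication. We also prove that it drops into $\CLS=\PPAD\cap\PLS$ as soon as two of the agents share a valuation. This places the Jordan curve problem of Adler, Daskalakis, and Demaine (2016) in \CLS, so that problem is not \PPAD-complete unless $\PPAD=\CLS$.
\end{abstract}

\section{Introduction}

Cake-cutting is the standard model for sharing a divisible resource among people who value its parts differently. The cake is the interval $[0,1]$, and each of $n$ agents assigns a value to every subinterval. We seek a \emph{connected} allocation, which gives each agent one interval, that is \emph{envy-free}: every agent likes her own piece at least as much as any other. Such an allocation exists for all continuous nonnegative valuations that vanish on empty pieces \cite{Str80,Woo80,Su99}. The valuations need not be additive or even monotone.

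The existence proofs are topological and give no fast way of finding the allocation. For algorithmic purposes one tolerates envy $\eps$, and calls a method efficient if its cost is polynomial in $\log(1/\eps)$. The cost can be counted in value queries, in bits exchanged by the agents, or in running time when the valuations are given as programs.

For two agents, cut-and-choose is efficient in all three senses. For four agents with general valuations, Hollender and Rubinstein \cite{HR23} proved $\poly(1/\eps)$ lower bounds on queries and on communication, as well as \PPAD-completeness. They left three agents open in all three models.

Hollender, Maystre, and Risse \cite{HMR26} resolved the query model. They reduce from the \emph{Jordan curve problem} of Adler, Daskalakis, and Demaine \cite{ADD16}: given two parametrized curves joining the two pairs of opposite corners of a square, find a time on each curve at which they meet. They show that this problem is hard for \UEOPL, a subclass of \CLS, and that it reduces to cake-cutting with three identical agents. They describe the remaining gap between \UEOPL{} and \PPAD{} as a major challenge for both problems, and ask in particular whether the Jordan curve problem lies in \PLS. Their instances give no communication lower bound, because any one of three identical agents can solve the problem alone.

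\paragraph{Our contribution.}
We settle the three-agent problem in the two remaining models. It requires $\poly(1/\eps)$ randomized communication (Theorem~\ref{thm:cc}), and it is \PPAD-complete (Theorem~\ref{thm:ppad}). By the reduction from $n$ to $n+1$ agents in \cite[Lemma~A.1]{HR23}, both statements extend to every fixed $n\ge3$.

We also show that the earlier route could not have reached \PPAD-hardness, barring a collapse. When two of the three agents have the same valuation, the problem lies in \CLS{} (Theorem~\ref{thm:cls}). So does the Jordan curve problem (Corollary~\ref{cor:jordan}), which answers the question of \cite{HMR26} about \PLS. Unless $\PPAD=\CLS$, three different agents are therefore strictly harder than three identical ones. There is no such gap for four agents, where identical valuations are already \PPAD-hard \cite{HR23}.

\begin{table}[t]
\centering\small
\renewcommand{\arraystretch}{1.35}
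\begin{tabular}{|r|c|c|c|c|}
\hline
 & $n=2$ & $n=3$, two alike & $n=3$ & $n\ge4$\\ \hline
queries & $O(\log(1/\eps))$ & $\poly(1/\eps)$ & $\poly(1/\eps)$ & $\poly(1/\eps)$\\ \hline
communication & $O(\log(1/\eps))$ & $O(\log(1/\eps))$ & $\poly(1/\eps)$ $(\star)$ & $\poly(1/\eps)$\\ \hline
computation & polynomial time & in \CLS{} $(\star)$ & \PPAD-complete $(\star)$ & \PPAD-complete\\ \hline
\end{tabular}
\caption{General valuations, fixed $n$. Starred entries are new. An entry $\poly(1/\eps)$ stands for polynomial upper and lower bounds. The query lower bounds for $n=3$ are from \cite{HMR26}, and the lower bounds for $n\ge4$ are from \cite{HR23}.}
\label{tab:summary}
\end{table}

\paragraph{Open problems and future directions.}
Table~\ref{tab:summary} shows the resulting classification. We leave two questions open.
\begin{itemize}
\item The Jordan curve problem and cake-cutting with three identical agents are \UEOPL-hard and lie in \CLS. Is either of them complete for one of these classes?
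\item The exponent in our communication lower bound is small. What is the right one?
\end{itemize}

\paragraph{Further related work.}
Deng, Qi, and Saberi \cite{DQS12} proved membership in \PPAD. They also proved hardness in a broader model, where the value of a piece may depend on the whole division. The communication model for cake-cutting is due to Br\^anzei and Nisan \cite{BN19}. For \emph{monotone} valuations there are efficient algorithms for three \cite{DQS12}, four \cite{HR23}, and five agents \cite{FHLT26,MS26}. For additive valuations, Mackenzie and Suzuki \cite{MS26} prove a query lower bound from seven agents and \PPAD-completeness from thirteen. Kawase, Roy, and Sanpui \cite{KRS26} prove \PPAD-completeness for explicitly given additive valuations when $n$ is part of the input. Nguyen and Cook \cite{NC12} showed that the discrete Jordan curve theorem has proofs in a weak theory when the curve is simple and given as a sequence, an earlier sign that a parametrization makes the theorem easier.

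\section{Technical Overview}

Let $x$ and $y$ be the lengths of the left and right pieces. Each agent colors the point $(x,y)$ with $\cL$, $\cM$, or $\cR$, according to whether she prefers the left, middle, or right piece. Her value for the middle piece is an arbitrary function of $(x,y)$, so the color $\cM$ can be placed freely. Her values for the outer pieces have the form $a(x)$ and $c(y)$. The choice between $\cL$ and $\cR$ is thus always a comparison between the height $a(x)$ of a column and the height $c(y)$ of a row. This restriction is the obstacle to embedding an arbitrary Sperner coloring.

\subsection{Overview of the upper bound}
For a single valuation the obstacle is real. The lowest line through a rectangle, whether column or row, misses one of the colors. This lets us compute the Sperner parity of the two parts into which it cuts the rectangle. Such cuts may be very unbalanced, but a binary search on height skips over many of them at once and halves the area. We obtain a polynomial-time algorithm that uses an oracle for the lowest line in an interval. Local search then replaces the oracle.

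\subsection{Technical highlight: a majority of three comparisons}
With three valuations, what matters is the majority of three comparisons. We let $x$ encode a point $p$ that sweeps a grid column by column, and we let $y$ encode a point $q$ that sweeps it row by row. The three agents compare $p$ with $q$ under the linear forms
\[
\varphi_1(p)=p_1,\qquad \varphi_2(p)=p_2,\qquad \varphi_3(p)=-p_1-p_2 .
\]
The forms sum to zero. So if one agent has a tie, either the other two disagree or all three have ties. In both cases the tie-breaking rule controls the majority. Around each place where $p=q$, the ties form a long cross whose color we can choose, and the crosses of neighboring grid vertices meet. We can therefore draw any two-colored grid.

\subsection{Overview of the communication lower bound}
We keep a principle from the \textsc{Intersection End-of-Line} problem of \cite{HR23}: an edge that is absent is suspected of being present by at most one party. The difficulty arises where two edges cross in the plane. Two different parties may each wrongly suspect one of them. With four agents, the other two can overrule them. With three agents, only one is left.

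We remove all crossings before any cake is involved. We label wires by sets of inputs and build a crossover using only forks, each controlled by a bit that two of the parties know. The resulting planar problem is the subject of Section~\ref{sec:lit}, and Section~\ref{sec:cake} turns it into valuations.

\section{Preliminaries}

We use the model of \cite{HR23}. A \emph{valuation} is a function $v\colon[0,1]^2\to[0,1]$, where $v(a,b)$ is the value of $[a,b]$. It satisfies $v(a,b)=0$ for $b\le a$, and $|v(a,b)-v(a',b')|\le|a-a'|+|b-b'|$. A \emph{division} is a pair $0\le\ell\le r\le1$, with pieces $\cL=[0,\ell]$, $\cM=[\ell,r]$, and $\cR=[r,1]$. It is \emph{$\eps$-envy-free} if the pieces can be matched to the agents so that nobody values another piece more than $\eps$ above her own. We write $[N]=\{1,\dots,N\}$.

\paragraph{Communication complexity.}
Each agent knows only her own valuation. The agents write on a shared blackboard, may use public randomness, and must announce a solution with probability at least $2/3$.

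\paragraph{Computational complexity.}
The valuations are Turing machines with a polynomial time bound, and $\eps$ is written in binary. As usual, a witness that an input is not a valuation is also accepted as a solution. The problem lies in \PPAD{} \cite{DQS12}. A problem lies in \PLS{} if it reduces to the following task: given polynomial-time functions assigning to each string of a fixed length a neighbor and a nonnegative integer cost, find a string whose neighbor is not cheaper. We use the theorem that $\CLS=\PPAD\cap\PLS$ \cite{FGHS23}.

\section{Membership in CLS When Two Agents Are Alike}\label{sec:cls}

\begin{theorem}\label{thm:cls}
For three agents of whom two have the same valuation, finding an $\eps$-envy-free connected allocation lies in \CLS.
\end{theorem}

The Jordan curve problem has a polynomial-time black-box reduction to cake-cutting with three identical agents \cite[Theorem~3.2]{HMR26}. This gives the following.

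\begin{corollary}\label{cor:jordan}
The Jordan curve problem lies in \CLS.
\end{corollary}

Our proof is also black-box, and \PPAD{} has no black-box reduction to \PLS{} \cite{Mor01,BM04}. So, unconditionally, neither problem is \PPAD-hard under black-box reductions.

\subsection{Reduction to an ordered Sperner problem}

\begin{definition}[\textsc{Ordered Sperner}]
The \emph{lines} of the grid $\{0,\dots,T\}^2$ are its columns and rows.
\begin{description}
\item[Input] Circuits describing distinct \emph{heights} in $\{0,\dots,\Lambda-1\}$ for the lines, and the set of points colored $\cM$. Any other point has color $\cL$ if its column is higher than its row, and color $\cR$ otherwise. It is promised that column $0$ and row $0$ are the two lowest lines, that $(0,0)$ has color $\cM$, and that column $T$ and row $T$ contain no $\cM$.
\item[Output] A unit square whose corners carry all three colors.
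\end{description}
\end{definition}

Let $v$ be the shared valuation. It suffices to find three pieces whose values under $v$ differ by at most $\eps$, since the remaining agent can then choose first. If $v(0,1)=0$, the division $(0,1)$ works. Otherwise, let $T=\lceil4/\eps\rceil$ and
\[
\alpha(x)=v(0,x/T),\qquad \beta(x,y)=v(x/T,1-y/T),\qquad \gamma(y)=v(1-y/T,1).
\]
Give column $x$ the height $(\lfloor T\alpha(x)\rfloor,x,0)$ and row $y$ the height $(\lfloor T\gamma(y)\rfloor,y,1)$, encoded as integers in lexicographic order. Color $(x,y)$ with $\cM$ if $x+y<T$ and $\beta(x,y)>\max\{\alpha(x),\gamma(y)\}$. The promises hold.

Consider a unit square with all three colors. At its $\cL$ corner, $\beta\le\max\{\alpha,\gamma\}\le\alpha+1/T$. Moving to another corner changes $\alpha$ by at most $1/T$ and $\beta$ by at most $2/T$. At its $\cM$ corner we therefore have $\alpha<\beta\le\alpha+4/T$. The $\cR$ corner gives $\gamma<\beta\le\gamma+4/T$ in the same way. So the $\cM$ corner is the desired division, and it remains to put \textsc{Ordered Sperner} in \PLS.

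\subsection{An algorithm with a minimum oracle}

A \emph{minimum oracle} returns the lowest line in a given interval of columns, or of rows. The algorithm below maintains a rectangle of odd index, as in the bisection method of \cite{DQS12}. Rectangles bounded by extreme lines also appear in the study of dependent percolation \cite{BBS00,Win00}.

\begin{lemma}\label{lem:oracle}
With a minimum oracle, \textsc{Ordered Sperner} can be solved in polynomial time.
\end{lemma}

\begin{proof}
A \emph{box} is a grid rectangle of positive area. It is \emph{odd} if its boundary has an odd number of $\cL\cR$ edges, that is, unit edges with ends $\cL$ and $\cR$. When an odd box is cut in two, exactly one part is odd. We also use the following fact.
\begin{quote}
$(*)$ A walk that misses one of the colors has an odd number of $\cL\cR$ edges if and only if its two ends are colored $\cL$ and $\cR$.
\end{quote}
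By $(*)$, an odd unit square is a solution. The whole grid is odd. Indeed, column $0$ contains no $\cL$, row $0$ contains no $\cR$, and the rest of the boundary leads from an $\cR$ at $(0,T)$ to an $\cL$ at $(T,0)$ without meeting $\cM$.

The \emph{inner lines} of a box are the lines that meet its interior. Call a box \emph{tidy} if each of its sides lies on column $T$, on row $T$, or on a line lower than all inner lines. The whole grid is tidy. In a tidy box, each side misses a color once its two endpoints are removed. A low column misses $\cL$, a low row misses $\cR$, and column $T$ and row $T$ miss $\cM$. By $(*)$, we can decide whether a tidy box is odd by reading $O(1)$ colors.

Given a tidy odd box $B$, we now find either a solution or a tidy odd box of at most half the area. Repeating this $O(\log T)$ times proves the lemma.

Let $Q\subseteq B$ be a unit square containing the center of $B$. If $Q$ is odd, we are done. Otherwise, for $-1\le\lambda<\Lambda$, cut $B$ along all its inner lines of height at most $\lambda$, and let $B_\lambda$ be the part containing $Q$. All inner lines of $B_\lambda$ are higher than $\lambda$, so $B_\lambda$ is tidy. Each of its four sides can be found by binary search with the oracle.

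The box $B_{-1}=B$ is odd and $B_{\Lambda-1}=Q$ is not. Binary search on $\lambda$ thus finds a value for which $B_{\lambda-1}$ is odd and $B_\lambda$ is not. Since heights are distinct, the line of height $\lambda$ cuts $B_{\lambda-1}$ into $B_\lambda$ and one other box $B'$. This box is odd. It is tidy because the cut is along the lowest inner line of $B_{\lambda-1}$. Finally, the cut separates $B'$ from $Q$, so $B'$ lies within one half of $B$.
\end{proof}

\subsection{Replacing the oracle by local search}

Guessing oracle answers and improving them lexicographically is a standard device; compare Buss and Kraj\'i\v cek \cite{BK94}. What needs checking is that wrong answers do no harm as long as the algorithm sees nothing that refutes them.

\begin{lemma}
\textsc{Ordered Sperner} reduces to a problem in \PLS.
\end{lemma}

\begin{proof}
Run the algorithm of Lemma~\ref{lem:oracle} with $2\Lambda$ as its bound on heights, and let it read the four corners of its output. Let $k$ be a polynomial bound on its number of steps.

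A \emph{guess} is a sequence of $k$ lines. It defines a run of at most $k$ steps. In this run, the $j$th oracle call is answered by the $j$th guessed line if that line lies in the queried interval, and by the first line of the interval otherwise. The cost of the guess is the sequence of heights of the answers, padded at the end with zeros to length $k$ and read as a number in base $\Lambda$.

Call a line \emph{seen} if it is one of the four outer lines, is an oracle answer, has its height read, or passes through a point whose color is read. Suppose that some seen line lies in the $j$th queried interval and is lower than the $j$th answer. The neighbor of the guess is then obtained by taking the first such $j$ and putting such a line in position $j$. The run is unchanged until the $j$th answer, so the cost decreases. If there is no such line, the guess is its own neighbor.

Take a guess of the second kind. Form a new instance by adding $\Lambda$ to the height of every unseen line, keeping the same $\cM$ points. This instance satisfies the promises. All heights and colors read in the run are unchanged, and every oracle answer is now correct. The run is therefore a correct execution on the new instance, and it outputs a square with all three colors. Those colors were read, so they are the same in the original instance.
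\end{proof}

Together with membership in \PPAD, this proves Theorem~\ref{thm:cls}.

\section{The Lit Grid Problem}\label{sec:lit}

Both lower bounds pass through one planar problem. Let $N\ge3$. The lines $x=j$ and $y=k$, for $j,k\in[N]$, form a grid with vertex set $[N]^2$. Its \emph{edges} are the unit segments between vertices, and it has $4N$ unbounded \emph{rays}. Its faces are $F_{j,k}$ for $0\le j,k\le N$, where $F_{j,k}$ has $j$ of the lines to its left and $k$ of them below it.

\begin{definition}[\textsc{Lit Grid}]
Every vertex is colored $\cL$ or $\cR$, and each of three agents \emph{lights} a set of faces. A face is \emph{bright} if all agents light it, and \emph{dark} if none does. Some interior vertices are \emph{switches}, and each switch has one designated \emph{blind} agent. The other vertices are \emph{ordinary}. The following is promised.
\begin{enumerate}
\item No face is lit by exactly two agents.
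\item The faces $F_{N-1,N}$ and $F_{N,N}$ are bright, and all other unbounded faces are dark. Vertex $(N-1,N)$ has color $\cR$, and vertex $(N,N)$ has color $\cL$.
\item No two switches share a row or a column. The horizontal neighbors of a switch have color $\cL$, and its vertical neighbors have color $\cR$.
\end{enumerate}
\begin{description}
\item[Input] The positions of the switches, their blind agents, and the colors of ordinary vertices are public. Each agent also knows which faces she lights, and the color of every switch at which she is not blind.
\item[Output] An edge whose ends have different colors and whose two faces are not compatible. Two faces are \emph{compatible} if both are bright, or if some two agents light neither of them.
\end{description}
\end{definition}

By the first promise, any two faces lit by the same agents are compatible.

\begin{lemma}\label{lem:lit-cc}
\textsc{Lit Grid} requires $N^{\Omega(1)}$ randomized communication.
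\end{lemma}

\begin{lemma}\label{lem:lit-ppad}
When the colors and lights are given by circuits, \textsc{Lit Grid} is \PPAD-hard, even without switches.
\end{lemma}

\subsection{Number-on-Forehead End-of-Line}

Fix a directed \emph{host graph} $H$ with edge set $E$ and a special vertex $0$, and a function $g\colon\Sigma^3\to\{0,1\}$. An input is a triple $\sigma=(\sigma_1,\sigma_2,\sigma_3)$ with $\sigma_i\in\Sigma^E$. Agent $i$ has $\sigma_i$ on her forehead, meaning that she sees exactly the other two components. An edge $e$ is \emph{present} if $g(\sigma_1(e),\sigma_2(e),\sigma_3(e))=1$. A vertex is \emph{unbalanced} if its in-degree and out-degree in the present edges differ, where vertex $0$ is credited with one extra incoming edge.

An unbalanced vertex is an \textsc{End-of-Line} solution. So the three-party case of \cite[Lemma~7.2]{HR23}, which combines results of \cite{She14,GP18,GR18}, gives the following.

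\begin{lemma}[\cite{HR23}]\label{lem:nof}
There are a finite alphabet $\Sigma$, a function $g$, and host graphs with $n$ vertices and constant degree, for which finding an unbalanced vertex requires $\widetilde\Omega(\sqrt n)$ randomized communication.
\end{lemma}

Let $S$ be a set of inputs. Agent $i$ \emph{suspects} $S$ if some member of $S$ agrees with the true input outside her forehead. Call $S$ \emph{closed} if it contains every input on which two agents suspect it. A closed set is suspected by all three agents if it contains the true input, and by at most one otherwise. Every product $S_1\times S_2\times S_3$ is closed.

For $E'\subseteq E$, an \emph{$E'$-atom} is a set of inputs obtained by fixing all three foreheads on $E'$. Atoms are products.

\begin{claim}\label{clm:union}
If two $E'$-atoms differ on exactly one forehead, or on all three, then their union is closed.
\end{claim}

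\begin{proof}
In the first case the union is a product. In the second case, any two agents see a common forehead, and that forehead distinguishes the atoms. Two agents who suspect the union thus suspect the same atom, which then contains the input.
\end{proof}

\subsection{Removing the crossings}

A \emph{network} is a directed graph whose edges, called \emph{wires}, are labeled by closed sets. It does not depend on the input. It has three kinds of nodes.
\begin{itemize}
\item The unique \emph{root} has a single wire, which is outgoing and labeled by the set of all inputs.
\item A \emph{fork} has a \emph{trunk} with some label $S$, and two \emph{branches} labeled $S\cap D$ and $S\setminus D$. Membership in $D$ must depend on one forehead only. Either the trunk enters and both branches leave, or the reverse.
\item A \emph{terminal} has a single wire. It names a vertex of $H$ that is unbalanced on every input in the label of this wire.
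\end{itemize}

\begin{lemma}\label{lem:planar}
For the host graphs of Lemma~\ref{lem:nof}, there is a connected planar network of size $O(n^2)$.
\end{lemma}

\begin{proof}
Suppose that a product depends only on a set $E'$ of $O(1)$ host edges. A constant-size tree of forks splits it into its $E'$-atoms, by revealing one forehead at a time as in \cite{HR23}. All labels in the tree are products. The reversed tree merges the atoms again.

\paragraph{A network with crossings.}
For each host edge $e=(u,v)$ and each $\{e\}$-atom on which $e$ is present, run a wire with this label from $u$ to $v$. Run the root wire to vertex $0$. Now replace each vertex $v$ as follows, where $E_v$ denotes the set of host edges at $v$. Split every incoming wire into $E_v$-atoms, and produce every outgoing wire by merging $E_v$-atoms. For each atom, join incoming and outgoing copies in pairs. Copies are left over only if $v$ is unbalanced on that atom, and we end them at terminals naming $v$.

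This network has size $O(n)$, and each label is a product depending on $O(1)$ host edges. Draw it with $O(n^2)$ crossings, each between two wires.

\paragraph{The crossover.}
At a crossing, let $E'$ consist of the host edges on which the two labels depend. Split both wires into $E'$-atoms just before the crossing, and merge them just after it. This leaves $O(1)$ crossings between $E'$-atoms.

At each of these, the two incoming ends are adjacent. We may thus picture wires $A,A'$ that enter from below, in this order from left to right, and must leave above in the order $A',A$. There are three cases.
\begin{enumerate}
\item If $A=A'$, let the wires run side by side, as in the uncrossing of Chen and Deng \cite{CD09}.
\item If $A$ and $A'$ differ on one or three foreheads, merge them into $A\cup A'$ and split this wire in the other order. The union is closed by Claim~\ref{clm:union}. Any forehead on which the atoms differ can control both forks.
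\item Suppose that they differ on exactly two foreheads. Mixing their values on these foreheads gives four atoms $A_{st}$ with $s,t\in\{0,1\}$, where each index specifies one forehead. Choose the indices so that $A=A_{01}$ and $A'=A_{10}$. Add a wire $A_{00}$ on the left and a wire $A_{11}$ on the right. Writing $*$ for a union over an index, merge and split adjacent wires as follows:
\begin{align*}
A_{00},A_{01},A_{10},A_{11}&\;\longrightarrow\; A_{0*},A_{1*}\;\longrightarrow\; A_{**}\\
&\;\longrightarrow\; A_{*0},A_{*1}\;\longrightarrow\; A_{00},A_{10},A_{01},A_{11}.
\end{align*}
All labels are products, and each fork is controlled by one forehead. Lead the outgoing $A_{00}$ around the left side to become the incoming $A_{00}$, and do the same with $A_{11}$ on the right. The two middle wires have changed places without any crossing.
\end{enumerate}
Finally, keep only the component of the root.
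\end{proof}

\subsection{From the network to the grid}

\begin{figure}[t]
\centering
\begin{tikzpicture}[scale=0.85,thick]
\draw[blue] (-1,-2.4)--(-1,-1)--(-3.4,1.4) (-1,-1)--(2.1,2.1);
\draw[red,dashed] (1,-2.4)--(1,-1)--(3.4,1.4) (1,-1)--(-2.1,2.1);
\fill (0,0) circle (3pt);
\node at (0,-1.7) {trunk};
\node at (-1.7,0.7) {branch};
\node at (1.7,0.7) {branch};
\node at (0,1.5) {outside};
\end{tikzpicture}
\caption{A fork whose trunk enters from below. Solid sides have color $\cL$, dashed sides have color $\cR$, and the dot is the switch. Reversing the wires exchanges the colors.}
\label{fig:fork}
\end{figure}

\begin{proof}[Proof of Lemma~\ref{lem:lit-cc}]
Draw the network of Lemma~\ref{lem:planar} with the root on the outer face. Thicken each wire into a \emph{corridor}, with its left side colored $\cL$ and its right side colored $\cR$. At the root and at each terminal, close the corridor with a segment called a \emph{door}.

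At a fork, the outer sides of the two branches continue as the sides of the trunk. The two inner sides have different colors. Prolong them so that they cross once and each ends on the trunk side of its own color (Figure~\ref{fig:fork}). Their crossing is a switch. In cyclic order, the regions around it are the trunk, a branch, the outside, and the other branch.

The sides and doors form a plane graph of maximum degree four. Such a graph can be drawn along the lines of a grid of polynomial size, preserving its embedding \cite{Tam87}. After refining the grid by a polynomial factor, we reroute near each switch so that its $\cL$ sides are horizontal and it has a row and a column to itself. We also extend the root corridor through the outer face until its door is the edge from $(N-1,N)$ to $(N,N)$. The root wire leaves this edge downward, so its $\cL$ side begins at $(N,N)$, as required. We have $N=\poly(n)$.

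Ordinary vertices on a side take the color of that side, and all other ordinary vertices take $\cL$. An agent lights the faces inside a corridor exactly when she suspects its label. All other faces are dark, apart from $F_{N-1,N}$ and $F_{N,N}$. Since labels are closed, no face is lit by exactly two agents.

At a fork, the \emph{selected} branch is $S\cap D$ if $\sigma\in D$, and $S\setminus D$ otherwise. Give the switch the color of the inner side of the selected branch. Its blind agent is the one whose forehead determines $D$, so the other two know this color. Each agent can now compute her input without communication.

Consider a solution. Its two faces lie in different regions and its ends have different colors. It is therefore incident to a switch or lies on a door.

At a switch, two edges have ends of different colors. One separates the trunk from the selected branch. If $\sigma\in S$, both regions are bright. If not, two agents do not suspect $S$, and hence do not suspect its subsets either. The other edge separates the outside from the unselected branch. The label of that branch does not contain $\sigma$, so at most one agent lights it. Neither edge is a solution.

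The root door has bright faces on both sides. So the solution lies on the door of a terminal whose corridor is bright. The label of this corridor contains $\sigma$, and the terminal names an unbalanced vertex. Lemma~\ref{lem:nof} now gives the bound.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:lit-ppad}]
Up to a symmetry of the square, the following is the \PPAD-complete two-dimensional Brouwer problem of Chen and Deng \cite{CD09}. A circuit colors $[N]^2$ with three colors. The right column is $\cL$, the rest of the top row is $\cR$, and the rest of the boundary is $\cM$. The task is to find a unit square with all three colors.

Make a bounded face dark if it has an $\cM$ corner, and bright otherwise. Light the unbounded faces as promised, and recolor all $\cM$ vertices with $\cL$.

A solution edge separates a bright face from a dark one. The bright face is either bounded or $F_{N-1,N}$. In both cases the ends of the edge were originally colored $\cL$ and $\cR$. The only such edge on the boundary joins $(N-1,N)$ to $(N,N)$, and its unbounded face is bright. So the dark face is bounded, and its corners carry all three original colors.
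\end{proof}

\section{Lower Bounds for Envy-free Cake-cutting with Three Non-monotone Agents}\label{sec:cake}

\begin{theorem}\label{thm:cc}
Every randomized protocol that finds an $\eps$-envy-free connected allocation for three agents with general valuations uses $(1/\eps)^{\Omega(1)}$ bits.
\end{theorem}

\begin{theorem}\label{thm:ppad}
Computing an $\eps$-envy-free connected allocation for three agents with general valuations is \PPAD-complete.
\end{theorem}

Fix a \textsc{Lit Grid} instance. Each agent first uses her own input to paint a square of unit pixels with the colors $\cL,\cM,\cR$. She then converts this picture into a valuation.

\subsection{Embedding the Grid with Three Comparisons}

\paragraph{Bands and tiles.}
Let $J=\{-1,0,\dots,N+2\}$. List the points $p\in[N]\times J$ column by column, going up in odd columns and down in even ones. In this order, give each point a vertical \emph{band} ten pixels wide. List the points $q\in J\times[N]$ row by row in the same alternating manner, and give each a horizontal band ten pixels high. The bands of $p$ and $q$ meet in the \emph{tile} $(p,q)$. The tiles cover $K\times K$ pixels, where $K=10N(N+4)$.

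Add one more band on the right and one on top. These are the \emph{margins}, and they meet in the \emph{corner tile}. For a vertex $u$, we call $(u,u)$ its \emph{central tile}. The central tile of a switch is a \emph{switch tile}.

\paragraph{Base colors.}
Recall that $\varphi_1(p)=p_1$, $\varphi_2(p)=p_2$, and $\varphi_3(p)=-p_1-p_2$. For a pixel column $x$ in the band of $p$, and a pixel row $y$ in the band of $q$, set
\[
a_i(x)=10\varphi_i(p)+s_i(x),\qquad c_i(y)=10\varphi_i(q)+t_i(y).
\]
The \emph{base color} of agent $i$ at pixel $(x,y)$ is $\cL$ if $a_i(x)>c_i(y)$, and $\cR$ otherwise. All base colors are $\cR$ in the top margin, and $\cL$ in the rest of the right margin.

The offsets $s_i,t_i$ are zero on the bands of points outside $[N]^2$. On the two bands of a vertex $u$ they are as follows, where $X$ and $Y$ are coordinates measured from the center of $(u,u)$.
\begin{itemize}
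\item If $u$ is ordinary, let $f=4$ if it has color $\cL$ and $f=-4$ otherwise. Set $(s_1,s_2,s_3)=(0,f,f)$ and $(t_1,t_2,t_3)=(-f,0,0)$.
\item If $u$ is a switch and $i$ is blind, set $s_i=-2$ for $|X|<2$ and $s_i=0$ elsewhere. Set $t_i=-1$.
\item If $u$ is a switch and $i$ is not blind, set $s_i=-2$ for $|X|<3$ and $s_i=0$ elsewhere. Set $t_i=-3$ if $u$ has color $\cL$ and $|Y|<3$, and $t_i=-1$ otherwise.
\end{itemize}
Since $|s_i-t_i|<10$, the offsets matter only when $\varphi_i(p)=\varphi_i(q)$.

In the central tile of an ordinary vertex, all base colors equal the color of the vertex. In a switch tile, the blind agent has $\cR$ exactly on $|X|<2$. The other two agents have $\cR$ exactly on $|X|<3$, except that the square $|X|,|Y|<3$ takes the color of the switch.

\paragraph{Walls.}
For $\kappa\in\{\cL,\cR\}$, an edge is a \emph{$\kappa$-wall} if all its ordinary ends have color $\kappa$. So the horizontal edges at a switch are $\cL$-walls, and the vertical ones are $\cR$-walls. In addition, the upward ray at $(N-1,N)$ is an $\cR$-wall, and the rightward ray at $(N,N)$ is an $\cL$-wall. The walls are public. An edge that is not a wall has ends of different colors. A ray that is not a wall separates compatible faces.

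\paragraph{Drawing the grid.}
The \emph{block} of a vertex $u$ consists of the tiles $(p,q)$ with $p_1=u_1$ and $q_2=u_2$. The blocks are arranged like the vertices of the grid. Draw $u$ at the center of $(u,u)$. From there, draw four \emph{arms} along the center lines of its two bands, each ending at the center of the last tile in the block.

Let $u'=u+(0,1)$ be a vertex. The vertical bands of $u$ and $u'$ are adjacent. Let $q$ be the last listed point of row $u_2$, and let $q'$ be the next point in the list. Then $q_1=q_1'\in\{-1,N+2\}$. The upper arm of $u$ ends in $(u,q)$, and the lower arm of $u'$ ends in the diagonally adjacent tile $(u',q')$. Join the two ends through the center of a \emph{connecting tile}. This tile is $(u,q')$ if the edge $uu'$ is an $\cR$-wall, and $(u',q)$ otherwise.

For $u'=u+(1,0)$, let $p$ be the last listed point of column $u_1$, and let $p'$ be the next one. Join the arms ending in $(p,u)$ and $(p',u')$ through $(p,u')$ if the edge is an $\cR$-wall, and through $(p',u)$ otherwise. Draw the rays by extending the remaining arms straight to the boundary of the picture.

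The connecting tiles in the block of $u$ lie in its outermost bands, at most one on each side, and avoid both bands of $u$. Hence different edges and rays pass through different tiles, apart from the central tile of a common end. We obtain a public plane drawing of the grid along pixel boundaries, so each pixel lies in a well-defined face $F_{j,k}$.

A \emph{junction} is a point where four pixels meet. Distances below are in the $\ell_\infty$ norm.

\begin{claim}[Base colors along walls]\label{clm:wall}
Let $z$ be a junction within distance $1$ of a $\kappa$-wall, and not in the interior of a switch tile. Then some two agents have base color $\kappa$ on all four pixels at $z$. Any of these pixels inside a switch tile has base color $\kappa$ for all agents. The others touch no wall of the opposite color.
\end{claim}

\begin{proof}
The four pixels lie in tiles through which the wall passes. Walls of opposite colors share only switch tiles, which gives the last statement.

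If one of the pixels lies in a switch tile, then $z$ is on the boundary of that tile. For $\kappa=\cL$ the pixel has $|X|>4$. For $\kappa=\cR$ it has $|X|<2$ and $|Y|>4$. In both cases all three base colors are $\kappa$. All three are also $\kappa$ in the central tile of an ordinary end, and in a margin tile on the wall.

It remains to find two agents who have base color $\kappa$ throughout the other tiles of the wall. For a tile $(p,q)$, write $\Delta_i=\varphi_i(p)-\varphi_i(q)$.

Suppose that the wall is vertical in the grid. On an arm of its end $u$ we have $\Delta_2=0$, so the color of agent 2 is decided by the offsets. If $u$ is ordinary, then $s_2=f$ and $|t_2|\le3$, which gives color $\kappa$. If $u$ is a switch, then $s_2\le0=t_2$, because no other switch lies in its row. This gives $\cR=\kappa$. On the connecting tile, $\Delta_2$ is $+1$ for an $\cL$-wall and $-1$ for an $\cR$-wall. So agent 2 has color $\kappa$ throughout.

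Along these tiles, $p_1$ stays fixed, while $q_1$ moves away from it to an end of $J$ and, for an edge, returns. So $\Delta_1$ has a constant nonzero sign. Moreover, $\Delta_2=0$ except on the connecting tile, where $|\Delta_2|=1<2\le|\Delta_1|$. Hence $\Delta_3=-\Delta_1-\Delta_2$ has the opposite sign throughout. One of agents 1 and 3 therefore has color $\kappa$ on all these tiles.

For a horizontal wall, exchange the roles of agents 1 and 2. On an arm of an ordinary vertex, $t_1=-f$ and $|s_1|\le2$, which gives agent 1 color $\kappa$. On an arm of a switch, $t_1<0=s_1$, which gives $\cL=\kappa$. The rest of the argument is the same.
\end{proof}

\paragraph{Final colors.}
Agent $i$ repaints a pixel with $\cM$ if at least one of the following rules applies. Otherwise she keeps its base color.
\begin{enumerate}
\item[(a)] The pixel lies in a face that she does not light.
\item[(b)] The pixel lies outside the switch tiles and touches a wall whose color differs from her base color on that pixel.
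\item[(c)] The pixel lies in the square $|X|,|Y|<2$ of a switch tile at which she is blind.
\end{enumerate}
Her picture depends only on her own input. Call a junction \emph{safe} if, on its four pixels, either some color is used by no agent, or two agents use only one color and it is the same for both.

\begin{claim}[Unsafe junctions reveal solutions]\label{clm:safe}
Every unsafe junction lies in the relative interior of the drawing of a solution edge.
\end{claim}

\begin{proof}
Let $z$ be a junction that is not in the relative interior of a solution edge. We show that it is safe. If the one or two faces at $z$ are compatible and not bright, then two agents paint all four pixels $\cM$ by rule (a). So whenever the faces at $z$ are compatible, we may assume that they are bright.

\emph{Case 1: $z$ is in the interior of a switch tile.} Let $\kappa$ be the color of the switch. Suppose first that $z$ lies on a $\kappa$-wall, which includes the case that $z$ is the center. If $\kappa=\cR$, the four pixels have $|X|<1$, and nobody uses $\cL$ there. If $\kappa=\cL$, they have $|Y|<1$. The only base color $\cR$ there belongs to the blind agent, and rule (c) repaints it. So nobody uses $\cR$.

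Otherwise $z$ lies inside a face, or inside an edge whose ends have different colors. The faces at $z$ are thus compatible, and we assume that they are bright. Only rule (c) can apply. If it applies to none of the four pixels, nobody uses $\cM$. If it applies to one of them, then all four lie in $|X|,|Y|<3$. The two agents who are not blind use only $\kappa$ there.

\emph{Case 2: $z$ is not in the interior of a switch tile.} If $z$ is an ordinary vertex, nobody uses the color opposite to that of the vertex. If $z$ lies on a $\kappa$-wall, then all four pixels touch the wall. By rule (b) and Claim~\ref{clm:wall}, nobody uses the color opposite to $\kappa$.

Otherwise $z$ lies inside a face, or inside an edge or ray that is not a wall. The faces at $z$ are again compatible, and we assume that they are bright. Only rule (b) can apply. If none of the four pixels touches a wall, nobody uses $\cM$. If one of them touches a $\kappa$-wall, Claim~\ref{clm:wall} gives two agents with base color $\kappa$ on all four pixels. By the same claim, rule (b) repaints none of these pixels for those two agents. They therefore use only $\kappa$.
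\end{proof}

We record two facts about the boundary. The first pixel column and the first pixel row lie in dark faces, so everybody paints them $\cM$. The pixels that touch the corner tile lie in $F_{N,N}$ and touch no wall, so nobody paints them $\cM$.

\subsection{Construction of Valuations}

Let $W=31N$ and $T=3K$. Note that $|a_i|,|c_i|\le20N+24\le30N$. For integers $0\le x,y\le T$, define
\[
A_i(x)=\begin{cases}0&x=0,\\ W+a_i(x)&1\le x\le K,\\ 6W&x>K,\end{cases}
\qquad
C_i(y)=\begin{cases}0&y=0,\\ W+c_i(y)+\frac12&1\le y\le K,\\ 6W&y>K.\end{cases}
\]
For arguments up to $K$, these values lie in $[0,2W]$. At each pixel outside the corner tile we have $|A_i-C_i|\ge\frac12$, and $A_i>C_i$ exactly when the base color is $\cL$.

A pair $(x,y)$ with $x+y\le T$ represents the division $(x/T,1-y/T)$. Set $V_i(0,x/T)=A_i(x)$ and $V_i(1-y/T,1)=C_i(y)$. Both formulas give $6W$ for the whole cake. For $x,y\ge1$, set
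\[
V_i(x/T,1-y/T)=
\begin{cases}
0&\text{if $(x,y)$ is outside the picture or in the corner tile,}\\
13W&\text{otherwise, if agent $i$ paints pixel $(x,y)$ with $\cM$,}\\
\min\{A_i(x),C_i(y)\}&\text{otherwise.}
\end{cases}
\]
Since $T>2(K+10)$, empty intervals get value $0$.

Extend $V_i$ by the piecewise linear interpolation of \cite[Section~5.1]{HR23}. That is, split each square of the $1/T$-grid along its diagonal parallel to $\ell=r$, interpolate linearly on the triangles, and use the value $0$ for $r\le\ell$. Finally, let
\[
v_i=\frac{V_i}{13WT},\qquad \eps=\frac{1}{7\cdot13WT}=\Theta(N^{-3}).
\]
The grid values of $V_i$ lie in $[0,13W]$, so $v_i$ is $1$-Lipschitz and is a valuation.

\subsection{Analysis}

A piece of a division is \emph{weak} for agent $i$ if its value under $V_i$ is at least $\frac16$ below her average value for the three pieces. In an $\eps$-envy-free allocation, envy under $V_i$ is at most $\frac17$, so nobody receives a piece that is weak for her. We use three observations.
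\begin{enumerate}
\item[(W1)] At a pixel outside the corner tile, both pieces other than the agent's final color are weak for her. For color $\cM$, this holds because the outer pieces are worth at most $6W$. For the other colors, the two pieces have equal value and the third is worth at least $\frac12$ more.
\item[(W2)] A piece worth at most $2W$ is weak if another piece is worth at least $6W$.
\item[(W3)] A piece that is weak at all three vertices of an interpolation triangle is weak throughout it. Indeed, the values of all three pieces are affine functions on the triangle.
\end{enumerate}

\begin{lemma}\label{lem:reduction}
Every $\eps$-envy-free division determines a solution of the \textsc{Lit Grid} instance, using public information only.
\end{lemma}

\begin{proof}
The division lies in an interpolation triangle whose vertices belong to $\{x,x+1\}\times\{y,y+1\}$ for some $x,y\ge0$. By (W3), no piece can be weak for all agents at all of these vertices. This excludes the following cases.
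\begin{itemize}
\item \emph{$x=0$.} The left piece is worth at most $2W$. At a vertex $(0,y')$, one of $C_i(y')$ and $A_i(T-y')$ equals $6W$. At $(1,0)$, the middle piece is worth $6W$. At $(1,y')$ with $1\le y'\le K$, it is worth $13W$. At $(1,y')$ with $y'>K$, the right piece is worth $6W$. So $\cL$ is always weak by (W2). The case $y=0$ is symmetric.
\item \emph{$x>K$ and $y<K$.} The left piece is worth $6W$ and the right piece at most $2W$, so $\cR$ is weak. The case $y>K$ and $x<K$ is symmetric.
\item \emph{$x\ge K$ and $y\ge K$.} At a vertex outside the picture or in the corner tile, $\cM$ is weak by (W2). Every other vertex is a pixel touching the corner tile. Nobody paints it $\cM$, so $\cM$ is weak by (W1).
\end{itemize}
Hence $1\le x,y\le K$ and $(x,y)\ne(K,K)$. The set $\{x,x+1\}\times\{y,y+1\}$ then consists of the four pixels at a junction $z$, and none of them is in the corner tile.

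Suppose that $z$ is safe. If some color is unused, then that piece is weak for everybody by (W1) and (W3). If two agents use only one common color, then both other pieces are weak for both of them, and one of the two must receive such a piece. Either way, the division is not $\eps$-envy-free.

So $z$ is unsafe. By Claim~\ref{clm:safe}, the unique edge of the public drawing through $z$ is a solution.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:cc}]
Each agent builds her valuation without communication, and the decoding in Lemma~\ref{lem:reduction} needs none either. Since $\eps=\Theta(N^{-3})$, the bound follows from Lemma~\ref{lem:lit-cc}.
\end{proof}

\subsection{Obtaining PPAD-hardness}

\begin{proof}[Proof of Theorem~\ref{thm:ppad}]
Membership is known \cite{DQS12}. For hardness, apply the construction to the instances of Lemma~\ref{lem:lit-ppad}, where $N$ is written in binary. The tile and block of a pixel are found by integer arithmetic. Within a block and any margin next to it, the drawing consists of $O(1)$ segments, determined by the colors of one vertex and its neighbors. So the face of a pixel, the walls it touches, and its colors can all be computed with $O(1)$ evaluations of the given circuits.

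Each $v_i$ can therefore be evaluated in polynomial time, and $\eps$ has $O(\log N)$ bits. The decoding in Lemma~\ref{lem:reduction} takes polynomial time for the same reason.
\end{proof}

\end{document}
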